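\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ethb}{\bar\eth}

\title{The Defect of Laplace eigenfunctions on surfaces:\\ universal quasi-symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper is about the sign of Laplace eigenfunctions on closed surfaces. We show that, once the eigenvalue dominates the curvature, each sign occupies at least a fixed proportion of the area, and that this proportion is the same for all surfaces.

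Let $(M,g)$ be a closed connected smooth Riemannian surface, with Gauss curvature $K$ and area element $dA$. An \emph{eigenfunction} with eigenvalue $E>0$ is a real function $f\not\equiv0$ such that $\Delta f+Ef=0$.

\begin{definition}
The Defect of $f$ is
$$D(f):=\Area\{f>0\}-\Area\{f<0\}=\int_M\sgn f\,dA\ .$$
\end{definition}

The Defect of a \emph{random} spherical harmonic is small and asymptotically Gaussian. This was proved by Marinucci and Wigman \cite{MW1,MW2} on $\mathbb S^2$, and Rossi \cite[Chapter 6]{Rossi} studied higher-dimensional spheres. An \emph{individual} eigenfunction need not be balanced: three plane waves with hexagonal symmetry already have a nonzero Defect (see \cite{KWY,MT}). The expected substitute is \emph{quasi-symmetry}, namely that $\Area\{f>0\}$ stays bounded below as $E\to\infty$. Donnelly and Fefferman \cite{DF} proved it for real-analytic metrics, with a constant depending on the metric (see also \cite{Nad}). The same statement for smooth metrics is known as the quasi-symmetry conjecture \cite{NPS,LM}.

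\medskip
$\bullet$ How unbalanced can a high-energy eigenfunction be, if we are also free to choose the surface?
\medskip

Our main result says that the imbalance has an absolute bound.

\begin{theorem}\label{main}
There exist absolute constants $c_0,C_0>0$ with the following property. On every closed smooth surface, every eigenfunction with eigenvalue $E\ge C_0\max_M|K|$ satisfies
$$\Area\{f>0\}\ge c_0\Area(M)\ ,\qquad \Area\{f<0\}\ge c_0\Area(M)\ .$$
In particular $|D(f)|\le(1-2c_0)\Area(M)$.
\end{theorem}

Nothing is assumed about the genus, the diameter, the injectivity radius or the derivatives of the curvature. For instance, one constant serves for all closed hyperbolic surfaces and all eigenvalues above $C_0$. The proof also covers potentials that oscillate at the scale of the wavelength.

\begin{theorem}\label{pot}
For every $\Lambda\ge1$ there exists $c(\Lambda)>0$ with the following property. Let $M$ be a closed smooth surface, let $E>0$ with $E\ge C_0\max_M|K|$, and let $V$ be a smooth function such that
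$$E\le V\le\Lambda E\ ,\qquad|\nabla V|\le\Lambda E^{3/2}\ .$$
Then every real solution $f\not\equiv0$ of $\Delta f+Vf=0$ satisfies $\Area\{f>0\}\ge c(\Lambda)\Area(M)$.
\end{theorem}

Theorem \ref{main} is the case $V\equiv E$ applied to $\pm f$, with $c_0=c(1)$. On a fixed surface the same absolute constant works in every open set.

\begin{theorem}\label{local}
Let $M$ be a closed smooth surface and $(f_j)$ a sequence of eigenfunctions whose eigenvalues tend to infinity. For every open set $\Omega\subset M$,
$$\liminf_{j\to\infty}\Area\big(\{f_j>0\}\cap\Omega\big)\ge c_0\Area(\Omega)\ .$$
\end{theorem}

The usual obstacle to quasi-symmetry is fast local growth, since on a single small disc a rapidly growing eigenfunction can be almost entirely of one sign \cite{NPS}.

\medskip
$\bullet$ How is the sign distributed at a \emph{typical} point of fast growth?
\medskip

It is asymptotically balanced. To state this, set $q=f^2+|\nabla f|^2/E$ and define the growth and the local Defect at $x\in M$ by
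$$\mathcal G_x(f):=\frac{\sup_{B(x,4/\sqrt E)}q}{\sup_{B(x,2/\sqrt E)}q}\ ,\qquad
D_x(f):=E\int_M\big(1-\sqrt E\,d(x,y)\big)_+\sgn f(y)\,dA(y)\ .$$

\begin{theorem}\label{balance}
For every $\varepsilon>0$ there exists $B$, depending only on $\varepsilon$, with the following property. If $E\ge C_0\max_M|K|$ and the injectivity radius of $M$ is at least $8/\sqrt E$, then every eigenfunction with eigenvalue $E$ satisfies
$$\Area\big\{x\in M:\ \mathcal G_x(f)>B\ \text{ and }\ |D_x(f)|>\varepsilon\big\}\le\varepsilon\Area(M)\ .$$
\end{theorem}

\subsection*{Related works}

For smooth surfaces, Nazarov, Polterovich and Sodin \cite{NPS} obtained the lower bound $c(M)/(\log E\,\sqrt{\log\log E})$ for the area of positivity. The sharp upper bound for the nodal length on smooth surfaces was recently proved in \cite{OAI}. Combined with Roy-Fortin's comparison between nodal length and average growth \cite{RF} and with the local estimate of \cite{NPS}, it yields quasi-symmetry with a constant depending on the surface. We therefore do not claim that statement as new. That route does not give Theorem \ref{main}, because no uniform bound on the nodal length holds under its hypothesis (Remark \ref{length}), and we make no use of it. For the sign of random eigenfunctions at small scales see \cite{KWY,MuW}.

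Dong \cite{Dong} discovered that $\log(|\nabla f|^2+Ef^2/2)$ is subharmonic up to an error of order $E$. The case $n=1$ of Proposition \ref{jets} is a version of his inequality. The computation behind that proposition is the classical one which shows that the holomorphic and antiholomorphic energies of a map differ by a topological term (see \cite{EW}). We carry it out with the spin operators of Newman and Penrose \cite{NP}, in the form used on surfaces by Guillemin and Kazhdan \cite{GK}.

\subsection*{Outline of the proofs and plan}

Let $q_1$ and $q_2$ measure the size of the first and second order jets of $f$. The new step is to apply Dong's type of inequality to \emph{both} and to compare the two.

After some background in \S1, we show in \S2 that $\Delta\log q_1$ and $\Delta\log q_2$ have bounded mass on most discs of wavelength size. On such a disc the local frequency $\log(q_2/q_1)$ is nonnegative and nearly harmonic, so Harnack's inequality leaves two possibilities, which we study in \S3. If the frequency is bounded, so is the growth of $f$, and both signs occupy a definite area. Otherwise the frequency is very large and slowly varying on most of the disc. Then $f$ looks like $e^{x}\cos y$ at its own small scale, and the signs are balanced. The theorems are deduced in \S4, and \S5 contains some final remarks.

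\section{Background: spin operators and conformal discs}

\subsection{Some notation}

Passing to a double cover, we may assume that $M$ is oriented. Replacing $g$ by $Eg$, we may assume that $E=1$. Thus, unless otherwise stated,
\begin{equation}\label{setting}
\Delta f+Vf=0\ ,\quad f\not\equiv0\ ,\quad 1\le V\le\Lambda\ ,\quad|\nabla V|\le\Lambda\ ,\quad|K|\le\kappa\ .
\end{equation}
Here $\kappa=1/C_0\le1/2$ is an absolute constant, fixed in Lemma \ref{charts}. We write $\D_r=\{z\in\mathbb C:|z|<r\}$. The Euclidean gradient, divergence and Laplacian are denoted by $\nabla_0$, $\dv_0$, $\Delta_0$, and the Lebesgue measure of a plane set $S$ by $|S|$. We set
$$\partial=\partial_1-i\partial_2\ ,\qquad\bar\partial=\partial_1+i\partial_2\ ,\qquad\text{so that}\quad\bar\partial\partial=\Delta_0\ .$$

\subsection{Spin operators}

In a holomorphic coordinate we have $g=e^{2\varphi}|dz|^2$ and $\Delta_0\varphi=-Ke^{2\varphi}$. A quantity of \emph{spin} $k\in\mathbb Z$ is given in each chart by a function $a$ such that $a\,e^{k\varphi}dz^k$ is globally defined. Its modulus $|a|$ is a function on $M$, its conjugate has spin $-k$, and spins add under multiplication. The components of the covariant derivative,
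$$\eth a:=e^{-\varphi}(\partial a-k\,a\,\partial\varphi)\ ,\qquad\ethb a:=e^{-\varphi}(\bar\partial a+k\,a\,\bar\partial\varphi)\ ,$$
have spin $k+1$ and $k-1$. Both operators obey the Leibniz rule, and $\overline{\eth a}=\ethb\bar a$. Moreover
\begin{equation}\label{comm}
\ethb\eth a-\eth\ethb a=e^{-2\varphi}\,[\,\bar\partial+k\bar\partial\varphi\,,\,\partial-k\partial\varphi\,]\,a=2kKa\ .
\end{equation}
We identify a spin $1$ quantity $b$ with the vector field whose orthonormal components are $(\re b,-\operatorname{Im}b)$. Then $\dv b=\re\ethb b$, and $\eth F=\nabla F$ for a real function $F$.

\subsection{Conformal discs}

Since $M$ may be collapsed, we work with immersed discs. Let $n(x,y)$ be the number of geodesics $[0,1]\to M$ of length less than $8$ from $x$ to $y$. For a positive Borel measure $\nu$ on $M$ set
$$\mathcal N\nu(x):=\int_Mn(x,y)\,d\nu(y)\ .$$

\begin{lemma}\label{charts}
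If $\kappa$ is small enough, the following holds.
\begin{enumerate}
\item[(a)] For every $x\in M$ there is an orientation preserving immersion $\iota=\iota_x:\D_7\to M$ with $\iota(0)=x$ and $\iota^*g=e^{2\varphi}|dz|^2$, where $|\varphi|\le1/100$. For every $\nu$ it satisfies $(\iota^*\nu)(\D_7)\le\mathcal N\nu(x)$. It is injective if the injectivity radius of $M$ is at least $8$.
\item[(b)] If $F\subset M$ is a Borel set and $F'$ is its $8$-neighborhood, then $\int_F\mathcal N\nu\,dA\le250\,\nu(F')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal B=\{|v|<8\}\subset T_xM$. By the Jacobi equation, for small $\kappa$ the map $\exp_x$ is an immersion on $\overline{\mathcal B}$, the metric $\tilde g=\exp_x^*g$ gives $\mathcal B$ area at most $250$, and $\tilde\Delta|v|^2\ge3$.

(a) Solve $\tilde\Delta\varphi=-K\circ\exp_x$ in $\mathcal B$ with zero boundary values. The maximum principle gives $|\varphi|\le\kappa(64-|v|^2)/3$, which is at most $1/100$ for small $\kappa$. The metric $e^{-2\varphi}\tilde g$ is flat, and in this metric the distance from $0$ to $\partial\mathcal B$ exceeds $7$. Its exponential map at $0$ is therefore a local isometry $\D_7\to\mathcal B$. This map is injective, because the developing map of the simply connected flat surface $\mathcal B$ is a left inverse. Let $\iota$ be its composition with $\exp_x$. A point $y$ has at most $n(x,y)$ preimages under $\iota$, and the claims follow.

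(b) The function $n$ is lower semicontinuous and symmetric, and it vanishes when $d(x,y)\ge8$. The integral $\int_Mn(y,x)\,dA(x)$ is the $\tilde g$-area of the ball of radius $8$ in $T_yM$. It remains to apply Fubini's theorem.
\end{proof}

\section{On the logarithm of the jets}

Define the quantities of spin $0$, $1$ and $2$
$$a_0=f\ ,\qquad a_1=\eth a_0\ ,\qquad a_2=\eth a_1\ ,$$
and the smooth functions
$$q_1=|a_0|^2+|a_1|^2=f^2+|\nabla f|^2\ ,\qquad q_2=q_1+|a_2|^2\ .$$

\begin{prop}\label{jets}
Set $\gamma=8\Lambda^2$. For $n=1,2$ the function $\log q_n$ is integrable, and in the sense of distributions
\begin{equation}\label{riesz}
\Delta\log q_n=\mu_n-\gamma+\dv Y_n\ ,
\end{equation}
where $|Y_n|\le5\Lambda$ and $\mu_n$ is a positive measure of total mass $\gamma\Area(M)$. Moreover there is a function $\sigma\ge0$ with $\sigma\,dA\le\mu_1$ such that, on $\{q_1>0\}$,
\begin{equation}\label{freq}
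|\nabla\log q_1|\le\Big(\frac{q_2}{q_1}\Big)^{1/2}+\Lambda\ ,\qquad
\frac{q_2}{q_1}\le1+\sigma+\big(|\nabla\log q_1|+\Lambda\big)^2\ .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the lowering operator is bounded.} Fix $n$ and write $q=q_n$. Sums run over $0\le k\le n$. Let $P^+=(\eth a_k)_{k\le n}$ and $P^-=(\ethb a_k)_{k\le n}$. Since $f$ is real, \eqref{setting} and \eqref{comm} give
$$\ethb a_0=\bar a_1\ ,\qquad\ethb a_1=-Va_0\ ,\qquad\ethb a_2=-(V-2K)a_1-a_0\,\eth V\ .$$
Hence $|P^-|^2\le\Lambda^2q$ if $n=1$, and $|P^-|^2\le6\Lambda^2q$ if $n=2$.

\smallskip
\emph{Step 2: an identity.} Consider the spin $1$ quantities
$$\alpha=\sum\bar a_k\,\eth a_k\ ,\qquad\beta=\sum a_k\,\overline{\ethb a_k}\ .$$
They satisfy $\eth q=\alpha+\beta$, $|\alpha|^2\le q|P^+|^2$ and $|\beta|^2\le q|P^-|^2$. By the Leibniz rule,
$$\ethb\alpha=|P^+|^2+\sum\bar a_k\,\ethb\eth a_k\ ,\qquad\ethb\beta=|P^-|^2+\sum a_k\,\overline{\eth\ethb a_k}\ ,$$
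so that by \eqref{comm}
$$\dv(\alpha-\beta)=|P^+|^2-|P^-|^2+2K\sum k|a_k|^2\ .$$
For $0<\epsilon\le1$ put $q_\epsilon=q+\epsilon$ and $Y_\epsilon=2\beta/q_\epsilon$, so that $|Y_\epsilon|\le5\Lambda$. We have $\nabla\log q_\epsilon-Y_\epsilon=(\alpha-\beta)/q_\epsilon$. Taking the divergence and using $\re\big[(\alpha-\beta)\overline{(\alpha+\beta)}\big]=|\alpha|^2-|\beta|^2$, we obtain
$$\Delta\log q_\epsilon-\dv Y_\epsilon=\Big(\frac{|P^+|^2}{q_\epsilon}-\frac{|\alpha|^2}{q_\epsilon^2}\Big)-\Big(\frac{|P^-|^2}{q_\epsilon}-\frac{|\beta|^2}{q_\epsilon^2}\Big)+\frac{2K\sum k|a_k|^2}{q_\epsilon}\ .$$
The first bracket is nonnegative, the second is at most $6\Lambda^2$, and the last term is at least $-2$. Therefore
\begin{equation}\label{meps}
\rho_\epsilon:=\Delta\log q_\epsilon-\dv Y_\epsilon+\gamma\ \ge\ \frac{|P^+|^2}{q_\epsilon}-\frac{|\alpha|^2}{q_\epsilon^2}\ \ge\ 0\ .
\end{equation}
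Since $M$ is closed, $\int_M\rho_\epsilon\,dA=\gamma\Area(M)$.

\smallskip
\emph{Step 3: letting $\epsilon\to0$.} By Green's representation formula, $\log q_\epsilon$ minus its mean is bounded in $L^1(M)$ uniformly in $\epsilon$. The means are bounded too, because $q$ is bounded away from zero on some open set. By monotone convergence $\log q\in L^1$, and in particular $q>0$ almost everywhere. Hence $Y_\epsilon$ converges boundedly almost everywhere to a field $Y_n$. It follows that $\rho_\epsilon$ converges as a distribution to a positive measure $\mu_n$ of mass $\gamma\Area(M)$. This proves \eqref{riesz}.

Now take $n=1$, and set $\sigma=|P^+|^2/q_1-|\alpha|^2/q_1^2$ on the open set $\{q_1>0\}$ and $\sigma=0$ elsewhere. On that open set the terms of \eqref{meps} converge locally uniformly, so $\sigma\,dA\le\mu_1$. As $P^+=(a_1,a_2)$,
$$\frac{q_2}{q_1}-1\ \le\ \frac{|P^+|^2}{q_1}=\sigma+\frac{|\alpha|^2}{q_1^2}\ \le\ \frac{q_2}{q_1}\ .$$
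Finally, $|\alpha|/q_1$ differs from $|\nabla\log q_1|$ by at most $|\beta|/q_1\le\Lambda$. This gives \eqref{freq}.
\end{proof}

Note that the nodal set has measure zero. Indeed $\nabla f=0$ almost everywhere on $\{f=0\}$, whereas $q_1>0$ almost everywhere.

\section{The sign on a conformal disc}

Set $\mu=\mu_1+\mu_2$. In this section we fix $L\ge1$ and consider a disc $\iota:\D_7\to M$ from Lemma \ref{charts} such that
\begin{equation}\label{mass}
(\iota^*\mu)(\D_7)\le L\ .
\end{equation}
The letter $C$ denotes constants that depend only on $\Lambda$ and $L$. We keep the names $q_n$ and $\sigma$ for the pullbacks, and write $u=f\circ\iota$ and $v_n=\log q_n$. Thus
\begin{equation}\label{flat}
\Delta_0u+Wu=0\ ,\qquad0.98\le W\le2\Lambda\ ,\qquad q_1=u^2+e^{-2\varphi}|\nabla_0u|^2\ ,
\end{equation}
with $W=e^{2\varphi}\,V\circ\iota$.

\subsection{The index of a disc}

\begin{lemma}\label{index}
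There exist harmonic functions $h$ and $H$ on $\D_7$ such that, with the holomorphic function $w=\partial h$,
\begin{align}
&q_1\le Ce^{h}\ \text{ on }\D_7\ ,&&\|v_1-h\|_{L^1(\D_7)}\le C\ ,\label{h}\\
&\log(1+|w|^2)\le H\ \text{ on }\D_6\ ,&&\|\log(1+|w|^2)-H\|_{L^1(\D_7)}\le C\ .\label{H}
\end{align}
\end{lemma}

\begin{proof}
In the chart, \eqref{riesz} reads $\Delta_0v_n=\iota^*\mu_n-\gamma e^{2\varphi}+\dv_0\tilde Y_n$ with $|\tilde Y_n|\le6\Lambda$. Let $\Gamma(z)=\frac1{2\pi}\log(|z|/14)$, and set
$$p_n=\Gamma*\iota^*\mu_n\ ,\qquad b_n=-\gamma\,\Gamma*(e^{2\varphi}1_{\D_7})+\sum_{i=1}^2\partial_i\Gamma*(\tilde Y_n^i\,1_{\D_7})\ .$$
On $\D_7$ we have $p_n\le0$ and, by \eqref{mass}, $\|p_n\|_{W^{1,1}}\le C$. We also have $|b_n|\le C$ and, since the Riesz transforms are bounded on $L^2$, $\|\nabla_0b_n\|_{L^2}\le C$. By Weyl's lemma $h_n=v_n-p_n-b_n$ is harmonic in $\D_7$, and
$$q_n\le Ce^{h_n}\ ,\qquad\|v_n-h_n\|_{W^{1,1}(\D_7)}\le C\ .$$
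The first inequality holds everywhere by continuity. This gives \eqref{h} with $h=h_1$.

Let $G=2+\sigma+|\nabla_0(v_1-h)|$, so that $\|G\|_{L^1(\D_7)}\le C$. Since $|w|=|\nabla_0h|$ and $q_2\ge q_1$, the two inequalities \eqref{freq} yield, almost everywhere,
$$1+|w|^2\le CG^2\,\frac{q_2}{q_1}\ ,\qquad\frac{q_2}{q_1}\le CG^2\,(1+|w|^2)\ .$$
Taking logarithms, we get $\|\log(1+|w|^2)-(h_2-h_1)\|_{L^1(\D_7)}\le C_1$ with $C_1=C_1(\Lambda,L)$. The function inside the norm is subharmonic. Averaging it over discs of radius $1$ shows that it is at most $C_1$ on $\D_6$. Thus \eqref{H} holds with $H=h_2-h_1+C_1$.
\end{proof}

We call $m:=H(0)$ the \emph{index} of the disc. By \eqref{H} the harmonic function $H$ is nonnegative on $\D_6$. Harnack's inequality then gives
\begin{equation}\label{harnack}
\frac m{11}\le H\le11m\ ,\qquad|\nabla_0H|\le22m\qquad\text{on }\D_5\ .
\end{equation}

\subsection{Discs of bounded index}

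\begin{lemma}\label{small}
For every $m_0$ there exist $B,c>0$, depending only on $\Lambda,L,m_0$, such that $m\le m_0$ implies
$$\sup_{\D_5}q_1\le B\sup_{\D_1}q_1\qquad\text{and}\qquad|\{u>0\}\cap\D_3|\ge c\ .$$
\end{lemma}

\begin{proof}
By \eqref{H} and \eqref{harnack}, $|\nabla_0h|\le e^{6m_0}$ on $\D_5$. By \eqref{h}, it follows that $v_1\le h(0)+5e^{6m_0}+C$ on $\D_5$, while the mean of $v_1$ over $\D_1$ is at least $h(0)-C$. This proves the first inequality.

If the second failed, there would be a sequence of such discs, possibly on different surfaces, with $|\{u_j>0\}\cap\D_3|\to0$. Multiply $u_j$ by a positive constant so that $\sup_{\D_1}q_1=1$. By the first inequality and elliptic estimates for \eqref{flat}, a subsequence converges in $C^1(\overline{\D_3})$. Its limit $u\not\equiv0$ satisfies $\Delta_0u+Wu=0$, where $W\ge0.98$ is a weak-$*$ limit of the potentials. By Fatou's lemma $u\le0$.

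Let $\chi>0$ be the first Dirichlet eigenfunction of $\D_3$. Its eigenvalue is $\lambda_1=j_{0,1}^2/9<0.65$. Green's formula gives
$$\int_{\D_3}(W-\lambda_1)\,|u|\,\chi=\int_{\partial\D_3}|u|\,\partial_\nu\chi\le0\ .$$
Hence $u\equiv0$ on $\D_3$, a contradiction.
\end{proof}

\subsection{Discs of large index}

Let $\|\chi\|_{\rm Lip}$ denote the sum of the sup norm and the Lipschitz constant of $\chi$ on $\D_3$.

\begin{prop}\label{large}
For every $\delta>0$ there exists $m_0=m_0(\Lambda,L,\delta)$ such that $m\ge m_0$ implies
$$\Big|\int_{\D_3}\chi\,\sgn u\Big|\le\delta\,\|\chi\|_{\rm Lip}\qquad\text{for every Lipschitz function }\chi\ .$$
\end{prop}

\begin{proof}
Fix $T\ge1$. Below, $o(1)$ denotes quantities that tend to zero as $m\to\infty$ with $\Lambda,L,T$ fixed, uniformly in all other data. Call $z\in\D_3$ \emph{good} if
$$v_1(z)\ge h(z)-T\qquad\text{and}\qquad\log(1+|w(z)|^2)\ge H(z)-T\ .$$
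By Lemma \ref{index}, the set $Z$ of points of $\D_3$ that are not good has measure at most $C/T$.

\smallskip
\emph{Step 1: the frequency is large and slowly varying.} Let $\Phi$ be holomorphic with $\re\Phi=H/2$, and put $\psi=we^{-\Phi}$. By \eqref{H}, $|\psi|\le1$ on $\D_6$, so $|\psi'|\le1$ on $\D_5$. By \eqref{harnack}, $|\Phi'|\le11m$ on $\D_5$. If $z$ is good, then $|\psi(z)|^2\ge e^{-T}-e^{-m/11}$, so $|\psi(z)|\ge e^{-T}$ for large $m$. Consequently
\begin{equation}\label{slow}
|w(z)|\ge e^{m/22-T}\ ,\qquad w(z')=(1+o(1))\,w(z)\quad\text{for }|z'-z|\le2m^{-2}\ .
\end{equation}

\smallskip
\emph{Step 2: blow-up at a good point.} Let $z$ be good, and put $N=|w(z)|$ and $S=N/m^2$. By \eqref{slow}, $N\to\infty$, and $S\ge\sqrt N$ for large $m$. Define
$$U(\zeta)=N\,e^{-h(z)/2}\,u\Big(z+\frac{2\zeta}{w(z)}\Big)\ ,\qquad|\zeta|\le S\ .$$
Since $dh=\re(w\,dz)$, \eqref{slow} gives $h(z+2\zeta/w(z))-h(z)=2\re\zeta+o(1)|\zeta|$. The bound $q_1\le Ce^h$ then becomes
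\begin{equation}\label{U}
\frac{|U(\zeta)|}N+|\nabla_0U(\zeta)|\le C\,e^{\re\zeta+o(1)|\zeta|}\ ,\qquad|\zeta|\le S\ .
\end{equation}
In particular $|U(-S)|\le CNe^{-S/2}=o(1)$. Integrating the gradient along the negative real axis, starting from $-S$, we find
\begin{equation}\label{axis}
|U(-s)|\le Ce^{-s/2}+o(1)\ ,\qquad0\le s\le S\ .
\end{equation}
Thus $U(0)$ is bounded. On the other hand, as $z$ is good,
$$e^{-T}\le q_1(z)\,e^{-h(z)}=\frac{U(0)^2}{N^2}+\frac{e^{-2\varphi(z)}}4\,|\nabla_0U(0)|^2\ ,$$
so $|\nabla_0U(0)|\ge e^{-T/2}$ for large $m$. Finally $|\Delta_0U|\le8\Lambda N^{-2}|U|$ by \eqref{flat}.

Take any sequence of discs and good points with $m\to\infty$. By elliptic estimates, a subsequence of the functions $U$ converges in $C^1_{\rm loc}(\mathbb C)$ to a nonconstant harmonic function $U_\infty$. By \eqref{U} the entire function $e^{-\zeta}\partial U_\infty$ is bounded, hence constant. So $U_\infty=\re(c\,e^\zeta)+c'$ with $c\ne0$, and \eqref{axis} forces $c'=0$.

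Along the subsequence, therefore, $\sgn U\to\sgn\cos(\operatorname{Im}\zeta+\arg c)$ almost everywhere. The integral of this limit over any vertical segment is at most $\pi$ in absolute value, so its mean over $\D_R$ is at most $2/R$ in absolute value. Since the sequence was arbitrary, we have proved
\begin{equation}\label{mean}
\Big|\frac1{\pi r^2}\int_{z+\D_r}\sgn u\Big|\le\frac2T+o(1)\qquad\text{if $z$ is good and }\ 2T\le r\,|w(z)|\le4T\ .
\end{equation}

\smallskip
\emph{Step 3: averaging.} Tile the plane by squares of side $m^{-2}$, and consider those squares $Q$ which lie in $\D_3$. Suppose that $Q$ contains a good point $z_Q$, and put $r=3T/|w(z_Q)|$. By \eqref{slow}, $r=o(1)m^{-2}$, and \eqref{mean} applies with this radius at every good point of $Q$. Convolving $1_Q$ with the normalized indicator of $\D_r$ changes it only within distance $r$ of $\partial Q$. Hence
$$\Big|\int_Q\sgn u\Big|\le\int_Q\Big|\frac1{\pi r^2}\int_{z+\D_r}\sgn u\Big|\,dz+o(1)|Q|\le\Big(\frac2T+o(1)\Big)|Q|+|Q\cap Z|\ .$$
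The resulting bound is trivial if $Q$ contains no good point. On each square $\chi$ oscillates by at most $2m^{-2}\|\chi\|_{\rm Lip}$, and the squares cover $\D_3$ up to a set of measure $o(1)$. Summing over $Q$,
$$\Big|\int_{\D_3}\chi\,\sgn u\Big|\le\Big(\frac CT+o(1)\Big)\|\chi\|_{\rm Lip}\ .$$
It remains to choose first $T$ and then $m_0$ large.
\end{proof}

\begin{cor}\label{disc}
There exists $c_1=c_1(\Lambda,L)>0$ such that \eqref{mass} implies $|\{u>0\}\cap\D_3|\ge c_1$.
\end{cor}

\begin{proof}
Take $m_0$ from Proposition \ref{large} with $\delta=1$. If $m\ge m_0$, choose $\chi\equiv1$. As the nodal set has measure zero, $|\{u>0\}\cap\D_3|\ge(9\pi-1)/2$. If $m\le m_0$, apply Lemma \ref{small}.
\end{proof}

\section{Proofs of the main results}

\begin{lemma}\label{count}
There exists $c(\Lambda)>0$ with the following property. Let $F\subset M$ be a Borel set and $F'$ its $8$-neighborhood. If $\mu(F')\le3\gamma\Area(F)$, then
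$$\Area\big(\{f>0\}\cap F'\big)\ge c(\Lambda)\Area(F)\ .$$
\end{lemma}

\begin{proof}
Put $L=1500\gamma$. By Lemma \ref{charts}(b) and Markov's inequality, $\mathcal N\mu\le L$ on a subset of $F$ of at least half its area. For $x$ in this subset the disc $\iota_x$ satisfies \eqref{mass}. With $\nu=1_{\{f>0\}}dA$, Corollary \ref{disc} gives $\mathcal N\nu(x)\ge(\iota_x^*\nu)(\D_7)\ge c_1/2$. Applying Lemma \ref{charts}(b) to $\nu$, we get $250\,\nu(F')\ge c_1\Area(F)/4$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{pot}]
By Proposition \ref{jets}, $\mu(M)=2\gamma\Area(M)$. Apply Lemma \ref{count} with $F=M$.
\end{proof}

For Theorem \ref{local} we need the following consequence of the Donnelly--Fefferman growth estimate \cite{DF}, which holds for smooth metrics. \emph{Given $(M,g)$ and $r>0$, there exists $C_r$ such that every eigenfunction with eigenvalue $E\ge1$ satisfies}
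\begin{equation}\label{DF}
\sup_{B(x,r)}|f|\ge e^{-C_r\sqrt E}\max_M|f|\qquad\text{for all }x\in M\ .
\end{equation}

\begin{proof}[Proof of Theorem \ref{local}]
In this proof $\Delta$, $dA$ and $\Area$ refer to the fixed metric $g$, and the constants $C$, $C_r$ may depend on it. We drop the index $j$ and normalize $\max|f|=1$. Let $q_n$ and $\mu_n$ be defined by the rescaled metric $Eg$, with $\Lambda=1$. Elliptic estimates at the wavelength scale give $q_n\le C$, and \eqref{riesz} becomes
\begin{equation}\label{unscaled}
\Delta\log q_n=\mu_n-\gamma E+\dv Y_n'\ ,\qquad|Y_n'|\le5\sqrt E\ .
\end{equation}

We claim that $\|\log q_n\|_{L^1}=o(E)$. Let $b$ be the solution of $\Delta b=\dv Y_n'$ with mean zero. It is continuous and $|b|\le C\sqrt E$. So $v=\log q_n-b$ satisfies $v\le C\sqrt E$ and $\Delta v\ge-\gamma E$. In a fixed finite conformal atlas, the functions $v+CE|z-z_0|^2$ are therefore subharmonic. Since $q_n\ge f^2$, \eqref{DF} shows that every coordinate disc of small radius $r$ contains a point $z_0$ with $v(z_0)\ge-C_r\sqrt E$. The sub-mean inequality on $z_0+\D_{2r}$, together with the upper bound on $v$, shows that the integral of $|v|$ over the original disc is at most $Cr^2(C_r\sqrt E+Er^2)$. Covering $M$ by $O(r^{-2})$ such discs, we get $\limsup E^{-1}\|v\|_{L^1}\le Cr^2$. The claim follows on letting $r\to0$.

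By the claim and \eqref{unscaled}, the positive measures $\mu/E$ converge to $2\gamma\,dA$ as distributions, hence weakly. Let $F\subset\Omega$ be compact and of positive area, and let $F'$ be its $8/\sqrt E$-neighborhood. For large $E$ we have $F'\subset\Omega$ and $\mu(F')\le3\gamma E\Area(F)$. Lemma \ref{count}, applied in the metric $Eg$, gives $\Area(\{f>0\}\cap\Omega)\ge c_0\Area(F)$. Finally let $F$ exhaust $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{balance}]
We return to the normalization $E=\Lambda=1$ and assume $\varepsilon\le1$. Put $L=500\gamma/\varepsilon$. By Lemma \ref{charts} and Markov's inequality, \eqref{mass} holds for $\iota=\iota_x$ whenever $x$ lies outside a set of area at most $\varepsilon\Area(M)$. Fix such an $x$. The map $\iota$ is injective, and $|\varphi|\le1/100$ implies
$$B(x,1)\subset\iota(\D_3)\ ,\qquad\iota(\D_1)\subset B(x,2)\ ,\qquad B(x,4)\subset\iota(\D_5)\ .$$
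Thus $D_x(f)=\int_{\D_3}\chi\sgn u$, where $\chi(z)=(1-d(x,\iota(z)))_+\,e^{2\varphi(z)}$. Since $\varphi$ and $\Delta_0\varphi$ are bounded on $\D_7$ by absolute constants, $\|\chi\|_{\rm Lip}\le A$ for an absolute constant $A$.

Take $m_0$ from Proposition \ref{large} with $\delta=\varepsilon/A$, and then $B$ from Lemma \ref{small}. If the index of the disc is at least $m_0$, then $|D_x(f)|\le\varepsilon$. Otherwise $\mathcal G_x(f)\le B$.
\end{proof}

\section{Final remarks}

\begin{remark}
Theorem \ref{main} contains the quasi-symmetry conjecture for smooth surfaces, for all eigenfunctions. Only finitely many eigenvalues lie below $C_0\max|K|$. On the unit sphere of each of the corresponding eigenspaces, $f\mapsto\Area\{f>0\}$ is positive and lower semicontinuous, hence bounded below.
\end{remark}

\begin{remark}\label{length}
Under the hypothesis of Theorem \ref{main}, the nodal length is not bounded by an absolute multiple of $\sqrt E\,\Area(M)$. Consider the torus $\mathbb R/\ell\mathbb Z\times\mathbb R/2\pi\mathbb Z$, with $\ell$ large and metric $ds^2+e^{-2t(s)}d\theta^2$. Choose $t\ge0$ smooth with
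$$t=0\ \text{ on }[0,1]\ ,\qquad|t'|,\,|t''|\le1\ ,\qquad t(s)\ge\tfrac12\operatorname{dist}(s,[0,1])-1\ .$$
Then $|K|\le2$, and the area is bounded independently of $\ell$. For an integer $k\ge\sqrt{2C_0}$, the lowest eigenfunction of the form $\psi(s)\cos k\theta$ has $k^2\le E\le k^2+\pi^2$, by the variational principle. Its nodal length is at least $2k\ell$, which is unbounded as $\ell\to\infty$.
\end{remark}

\begin{remark}
The constant $c_0$ comes from compactness arguments, and we have not determined its best value. The hexagonal example shows that this value is less than $1/2$. Our method also leaves open the symmetry conjecture on the round sphere $\mathbb S^2$, that is, whether $D(f)\to0$ along \emph{every} sequence of spherical harmonics of growing degree. Theorem \ref{balance} shows that the imbalance of a counterexample would have to come from discs of bounded growth.
\end{remark}

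\end{document}
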